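# Mutation equivalence of quivers is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a quiver $Q_0$ with 189 vertices, none frozen, such that no algorithm decides whether a given quiver is mutation equivalent to $Q_0$. This settles a problem of Fomin, Williams and Zelevinsky in the negative. The proof uses mutation periodicity, in the spirit of Fordy and Marsh, to make a quiver multiply integer matrices. A descent lemma for gradings then shows that other mutation sequences give no further equivalences. The same construction gives a cluster algebra whose cluster automorphism group is not finitely generated.

## 1. Introduction

A *quiver* is a finite directed multigraph without loops or 2-cycles. We identify it with its skew-symmetric integer exchange matrix. Write $Q\approx Q'$ if a sequence of mutations takes $Q$ to $Q'$ as labelled quivers. Write $Q\sim Q'$ if a sequence of mutations takes $Q$ to a quiver isomorphic to $Q'$. Both relations are called *mutation equivalence*.

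Fomin, Williams and Zelevinsky ask for an algorithm deciding mutation equivalence [FWZ, §2.6]. In 2022 Fomin raised the possibility that none exists (see [So, §1]).

### Previous results

Algorithms are known in the following cases:

* quivers with three vertices (Assem, Blais, Brüstle and Samson [ABBS]);
* quivers of finite mutation type, classified by Felikson, Shapiro and Tumarkin [FST];
* pairs of acyclic quivers (Caldero and Keller [CK]);
* pairs of four-vertex quivers, one of which is mutation-acyclic (Armstrong-Williams, Hirst, Jackson and Lee [AHJL]).

The last paper, from October 2026, records the general problem as open. In the other direction, Soukup [So] proved NP-hardness of two related reachability problems for quivers with frozen vertices. Fomin and Neville [FN] constructed arbitrarily long mutation cycles on any fixed number $n\ge4$ of vertices, which obstruct simple descent algorithms.

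### New results

**Theorem A.** *There is a quiver $Q_0$ with 189 vertices such that neither $\{Q: Q\sim Q_0\}$ nor $\{Q:Q\approx Q_0\}$ is a decidable set.*

**Corollary.** *The following hold for both $\sim$ and $\approx$.*

1. *For each fixed $n\ge189$, mutation equivalence of $n$-vertex quivers is undecidable.*
2. *No computable function of $Q$ bounds the length of a shortest mutation sequence joining $Q_0$ to an equivalent quiver $Q$. Nor is there a computable bound on the arrow multiplicities that a joining sequence needs to use.*
3. *Mutation equivalence of quivers is many-one equivalent to the halting problem.*

In particular, no computable mutation invariant is complete. Part 2 rules out an analogue of the known bounds on Reidemeister moves, a possibility raised in [So, §4.2].

Our second result concerns the cluster automorphism group of [ASS]. This group is finitely generated in finite mutation type (see [Is]). I know of no earlier example where finite generation fails.

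**Theorem B.** *There is a connected quiver with 30 vertices whose cluster automorphism group has a finite-index subgroup that is free of infinite rank. In particular, this group is not finitely generated.*

### Method and sources

Fordy and Marsh [FM] observed that if a mutation reproduces a quiver up to relabelling, then iterating it runs a fixed recurrence. The recurrence acts on the cluster variables, and also on any extra rows of the exchange matrix [FM, §10]. Their periodicity comes from the pairwise cancellation of the correction terms $\varepsilon(x,y)$ in the mutation rule.

We use such cancellation to build a quiver that is periodic in many different ways at once. The resulting recurrences on the extra rows are linear, and they generate a prescribed matrix group (§3). We choose this group to have an undecidable membership problem, using Mihailova's fibre products [Mi] (§5). The periodic part of our quiver is a "twist" in the sense of Galashin and Pylyavskyy [GP]; see [IIO] for related actions of reflection groups.

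The main difficulty is that every vertex may be mutated, in any order. We control all mutation sequences with a descent lemma (§§2 and 4). It is modelled on Markov descent and on Warkentin's forks [Wa], but it tracks degrees of cluster variables rather than arrow multiplicities.

## 2. Gradings and descent

Let $B=(b_{uv})$ be a quiver on a vertex set $V$. Vertices $u,v$ are *adjacent* if $b_{uv}\neq0$. Following [FM], put
$$\varepsilon(x,y)=\tfrac12\bigl(x|y|-y|x|\bigr).$$
The mutation $\mu_v$ negates row and column $v$. For $u,u'\ne v$ it replaces $b_{uu'}$ by
$$b_{uu'}+\varepsilon(b_{uv},b_{u'v}).$$
We shall use the identities
$$\varepsilon(x,y)+\varepsilon(-x,-y)=0,\qquad \varepsilon(x,y)+\varepsilon(x,-y)=x|y|. \tag{1}$$
A quiver is *even* if all its entries are even. Since $\varepsilon(x,y)\in\{0,\pm xy\}$, mutation preserves evenness.

A *grading* of $B$ is a vector $a\in\mathbb Z^V$ with $Ba=0$ (see [Gr]). We call $X=(B,a)$ a *graded quiver*, and $\sum_v a_v$ its *total degree*. With $[x]_+=\max(x,0)$, define
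$$w_v=\sum_u[b_{vu}]_+a_u=\sum_u[-b_{vu}]_+a_u=\tfrac12\sum_u|b_{vu}|a_u,\qquad \delta_v=w_v-2a_v .$$
The three sums agree because $Ba=0$.

To mutate $X$ at $v$, we mutate $B$ and replace $a_v$ by
$$a'_v=w_v-a_v=a_v+\delta_v,$$
leaving the other degrees unchanged. The result is again graded. Indeed, row $v$ only changes sign, and for $u\ne v$,
$$\sum_{u'\neq v}\bigl(b_{uu'}+\varepsilon(b_{uv},b_{u'v})\bigr)a_{u'}-b_{uv}a_v'=b_{uv}(-a_v+w_v-a'_v)=0 .$$
If the cluster variables $x_u$ have degrees $a_u$, then the exchange relation shows that the new cluster variable is homogeneous of degree $a_v'$.

Two facts follow directly from the formulas.

* **(F1)** The mutation $\mu_v$ is an involution on graded quivers, and it negates $\delta_v$.
* **(F2)** If $u\neq v$ are not adjacent in $X$, then $\mu_v$ does not change row $u$, $a_u$ or $\delta_u$. Moreover $\mu_u\mu_vX=\mu_v\mu_uX$.

Fix a starting quiver. For a word $\mathbf v=(v_1,\dots,v_n)$ in $V$, write $\mu_{\mathbf v}=\mu_{v_n}\cdots\mu_{v_1}$. Consider two *moves* on words:

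* delete two consecutive equal letters;
* interchange distinct letters $v_q,v_{q+1}$ that are not adjacent in the quiver reached after the first $q-1$ mutations.

The moves do not change the final graded quiver, by (F1) and (F2). They do not change the final seed either, since the exchange relation at a vertex involves only that vertex and its neighbours. Call a word *trivial* if moves reduce it to the empty word.

**Lemma 1.** *Let $X=(B,a)$ be even, with $a\ge0$ and $\delta_v>0$. Then $\mu_vX$ has nonnegative grading, and $\delta_u(\mu_vX)>0$ for every $u$ adjacent to $v$.*

*Proof.* We have $a'_v>a_v\ge0$. Let $u$ be adjacent to $v$, so that $|b_{uv}|\ge2$. One of the first two sums defining $w_v$ contains the term $|b_{uv}|a_u$, and all terms are nonnegative. Hence $w_v\ge2a_u$. Since $w_v>2a_v$, we get
$$a'_v=w_v-a_v>w_v/2\ge a_u .$$
The same reasoning in $\mu_vX$ gives $w_u(\mu_vX)\ge2a'_v>2a_u$. ∎

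**Lemma 2 (descent).** *Let $X=(B,a)$ be even, with $a\ge0$ and $\delta_u>0$ for all $u$. Let $\mathbf v$ be any word.*

1. *The grading of $\mu_{\mathbf v}X$ is nonnegative.*
2. *If $\delta_u(\mu_{\mathbf v}X)\ge0$ for all $u$, then $\mathbf v$ is trivial.*

*Proof.* Replace $\mathbf v$ by a shortest word $(v_1,\dots,v_n)$ obtainable from it by moves. Let $X_q$ be the graded quiver reached after $q$ steps. We prove by induction on $q$ that
$$\delta_{v_q}(X_{q-1})>0\qquad(1\le q\le n). \tag{2}$$

Assume (2) for all smaller indices. Then $X_0,\dots,X_{q-1}$ have nonnegative gradings. Put $u=v_q$. Let $s$ be the largest index in $\{1,\dots,q-1\}$ such that either $v_s=u$, or $v_s$ is adjacent to $u$ in $X_{s-1}$. Put $s=0$ if there is no such index. By (F2),
$$\delta_u(X_{q-1})=\delta_u(X_s).$$
There are three cases.

* If $s=0$, this number is positive by hypothesis.
* If $v_s$ is adjacent to $u$ in $X_{s-1}$, it is positive by Lemma 1 and the induction hypothesis.
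* If $v_s=u$, we can move the letter $v_q$ to the left past $v_{q-1},\dots,v_{s+1}$ and cancel it against $v_s$. This contradicts minimality.

This proves (2). Degrees therefore never decrease along the word, which gives part 1. If $n\ge1$, then (2) and (F1) give $\delta_{v_n}(X_n)<0$. So the hypothesis of part 2 forces $n=0$. ∎

## 3. Periodic quivers that multiply matrices

### The input

Fix an integer-valued symmetric bilinear form $\langle\ ,\ \rangle$ on $\mathbb Z^d$, possibly degenerate, and an integer $r\ge2$. Fix vectors $\beta_k^c\in\mathbb Z^d$, for $1\le k\le r$ and $c\in\{1,2,3\}$, satisfying:

* **(D1)** $\langle\beta_k^c,\beta_k^c\rangle=1$;
* **(D2)** $\beta_k^1\equiv\beta_k^2\equiv\beta_k^3\pmod 2$;
* **(D3)** for each $c$, the vectors $\beta_1^c,\dots,\beta_r^c$ generate $\mathbb Z^d$.

For a vector $\beta$ with $\langle\beta,\beta\rangle=1$, let $\rho_\beta(x)=x-2\langle x,\beta\rangle\beta$ be the associated reflection. Put
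$$G=\mathrm{GL}_d(\mathbb Z)^3,\qquad h_k=(\rho_{\beta_k^1},\rho_{\beta_k^2},\rho_{\beta_k^3})\in G,\qquad H=\langle h_1,\dots,h_r\rangle\le G,$$
and write $\gamma_{kl}^c=\langle\beta_k^c,\beta_l^c\rangle$. We shall attach a quiver $Q(g)$ to each $g=(g_1,g_2,g_3)\in G$.

### The weights

Let $T=\{z\in\{\pm1\}^3:z_1z_2z_3=1\}$. This set has four elements, and
$$\sum_{z\in T}z_c=0,\qquad \sum_{z\in T}z_cz_{c'}=\begin{cases}4&c=c',\\0&c\ne c'.\end{cases} \tag{3}$$
Thus $1,z_1,z_2,z_3$ form an orthogonal basis of the functions on $T$.

Put $I=\{1,\dots,r\}\times T$, and fix an even integer $N>2\max|\gamma^c_{kl}|$. For $i=(k,z)$ and $j=(l,z')$ in $I$, define
$$m_{ij}=\begin{cases}N+\dfrac12\displaystyle\sum_{c=1}^3(1-z_cz'_c)\,\gamma_{kl}^c&k\ne l,\\[2mm] 0&k=l.\end{cases} \tag{4}$$
This is symmetric in $i$ and $j$. The vectors $z,z'$ differ in zero or two coordinates, and by (D2) the parity of $\gamma_{kl}^c$ does not depend on $c$. Hence $m_{ij}$ is a positive even integer whenever $k\neq l$. From (3) we obtain
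$$\sum_{z\in T}z_c\,m_{(k,z),(l,z')}=-2z'_c\,\gamma_{kl}^c\qquad(k\ne l). \tag{5}$$

**Lemma 3.** *There is a nonsingular skew-symmetric matrix $\Omega=(\omega_{ij})_{i,j\in I}$ with $|\omega_{ij}|=m_{ij}$.*

*Proof.* Choose the signs above the diagonal independently and uniformly at random. In the Pfaffian, the terms belonging to distinct perfect matchings of $I$ are orthogonal random variables. So the expectation of $\det\Omega=\operatorname{Pf}(\Omega)^2$ is the sum, over all perfect matchings, of the products $\prod m_{ij}^2$ over matched pairs.

At least one summand is positive. To see this, split $T$ into two pairs $T',T''$, and match $\{k\}\times T'$ with $\{k+1\}\times T''$, taking $k$ modulo $r$. ∎

Fix such an $\Omega$. It can be found by a finite search.

### The quivers

The quiver $Q(g)$ has $8r+3d$ vertices, of two kinds:

* *core* vertices $(i,\sigma)$, with $i\in I$ and $\sigma=\pm1$;
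* *registers* $f=(c,p)$, with $c\in\{1,2,3\}$ and $1\le p\le d$.

All of them are mutable. Fix pairwise distinct positive even integers $\kappa_f$, one for each register. For $f=(c,p)$ and $i=(k,z)$, put
$$y_{fi}(g)=\kappa_f\,z_c\,(g_c\beta_k^c)_p ,$$
where the subscript $p$ denotes the $p$-th coordinate. Define $Q(g)$ by skew-symmetry and
$$b_{(i,\sigma),(j,\sigma')}=\sigma\sigma'\omega_{ij},\qquad b_{f,(i,\sigma)}=y_{fi}(g),\qquad b_{ff'}=0. \tag{6}$$
This quiver is even and connected. By (D3), the entries of row $f$ have greatest common divisor $\kappa_f$.

The *cell* $C_k$ consists of the eight core vertices $((k,z),\sigma)$. They are pairwise nonadjacent in $Q(g)$. Let $M_k$ be the operation of mutating once at each of them; by (F2), the order is irrelevant. Let $\tau_k$ be the permutation of the vertices that reverses $\sigma$ on $C_k$ and fixes everything else. For a permutation $\pi$, write $\pi Q$ for the quiver obtained from $Q$ by renaming each vertex $v$ as $\pi(v)$.

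**Proposition 4 (periodicity).** *For all $g\in G$ and all $k$, we have $M_kQ(g)=\tau_kQ(gh_k)$.*

*Proof.* By (F2), $M_k$ negates the entries with an index in $C_k$. For $u,u'\notin C_k$, it adds to $b_{uu'}$ the sum
$$\sum_{v\in C_k}\varepsilon(b_{uv},b_{u'v}),$$
computed in $Q(g)$. We check each kind of entry.

*Entries with an index in $C_k$.* Negating the entries between $C_k$ and the rest of the core is the effect of $\tau_k$. For $i=(k,z)$ we have $-y_{fi}(g)=y_{fi}(gh_k)$, because $\rho_\beta\beta=-\beta$. These register entries do not depend on $\sigma$, so $\tau_k$ does not affect them.

*Two core vertices outside $C_k$.* The contributions of $v=(i,+1)$ and $v=(i,-1)$ cancel, by the first identity in (1).

*A register $f=(c,p)$ and a core vertex $(j,\sigma')$, where $j=(l,z')$ and $l\neq k$.* By the second identity in (1), the two vertices $(i,\pm1)$ of $C_k$ together contribute $y_{fi}(g)\,m_{ij}$. By (5), the new entry is
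$$\begin{aligned}y_{fj}(g)+\kappa_f(g_c\beta_k^c)_p\sum_{z\in T}z_c\,m_{(k,z),j}&=\kappa_fz'_c\bigl(g_c(\beta_l^c-2\gamma_{kl}^c\beta_k^c)\bigr)_p\\&=y_{fj}(gh_k).\end{aligned}$$

*Two registers $f=(c,p)$ and $f'=(c',p')$.* Their entries at $((k,z),\sigma)$ have the form $z_c\xi$ and $z_{c'}\xi'$, with $\xi,\xi'$ independent of $z$ and $\sigma$. The total contribution is
$$\sum_{z\in T}\bigl(z_c\,\xi|\xi'|-z_{c'}\,\xi'|\xi|\bigr),$$
which vanishes by (3). ∎

The $\tau_k$ are commuting involutions that preserve every cell. Iterating Proposition 4 therefore gives
$$M_{k_n}\cdots M_{k_1}Q(g)=\tau_{k_1}\cdots\tau_{k_n}\,Q(g\,h_{k_1}\cdots h_{k_n}). \tag{7}$$

## 4. There are no other equivalences

The *standard grading* of $Q(g)$ is $1$ on the core and $0$ on the registers. It is a grading: in a core row the terms cancel on summing over $\sigma'$, and in a register row they cancel by (3).

For this grading, a core vertex $(j,\sigma)$ has $w_{(j,\sigma)}=\sum_im_{ij}\ge8$, so $\delta_{(j,\sigma)}>0$. A register has $\delta_f=w_f=\sum_i|y_{fi}(g)|>0$. Hence **$Q(g)$ with its standard grading satisfies the hypotheses of Lemma 2.**

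The next lemma shows that, for any grading, if one vertex of a cell lowers the total degree then they all do.

**Lemma 5.** *Every grading $a$ of $Q(g)$ vanishes on the registers, and the associated function $v\mapsto\delta_v$ is constant on each cell.*

*Proof.* Row $(i,\sigma)$ of the equation $Ba=0$ reads
$$\sigma\sum_j\omega_{ij}\bigl(a_{(j,+1)}-a_{(j,-1)}\bigr)-\sum_fy_{fi}(g)\,a_f=0 .$$
This holds for both values of $\sigma$, so each of the two sums vanishes for every $i$. Since $\Omega$ is nonsingular, $a_{(j,+1)}=a_{(j,-1)}$ for all $j$. Call this common value $a_j$.

The vanishing of the second sum says that
$$\sum_cz_c\sum_p\kappa_{(c,p)}\,a_{(c,p)}\,(g_c\beta_k^c)_p=0\qquad\text{for all }k,z.$$
By (3), each inner sum is zero. For fixed $c$, the vectors $g_c\beta^c_k$ generate $\mathbb Z^d$. So $a$ vanishes on the registers.

Now put
$$\hat a_k^0=\sum_{z\in T}a_{(k,z)},\qquad \hat a_k^c=\sum_{z\in T}z_c\,a_{(k,z)}\quad(c=1,2,3).$$
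Row $f=(c,p)$ of $Ba=0$ reads $2\kappa_f\bigl(g_c\sum_k\hat a_k^c\beta_k^c\bigr)_p=0$. As $g_c$ is invertible, $\sum_k\hat a^c_k\beta_k^c=0$. Pairing with $\beta_l^c$ gives
$$\sum_{k=1}^r\gamma_{kl}^c\,\hat a_k^c=0\qquad\text{for all }l,c. \tag{8}$$

Let $j=(l,z')$. By (4) and (3),
$$w_{(j,\sigma)}=\sum_im_{ij}a_i=\sum_{k\ne l}\Bigl(N+\frac12\sum_c\gamma^c_{kl}\Bigr)\hat a_k^0-\frac12\sum_cz'_c\sum_{k\ne l}\gamma_{kl}^c\hat a_k^c,$$
$$2a_j=\frac12\hat a_l^0+\frac12\sum_cz_c'\,\hat a_l^c .$$
Subtract the second line from the first. Since $\gamma_{ll}^c=1$, the coefficient of $z'_c$ in the difference is $-\frac12\sum_{k}\gamma_{kl}^c\hat a_k^c$, which is zero by (8). So $\delta_{(j,\sigma)}$ depends only on $l$. ∎

**Proposition 6 (rigidity).** *Let $g,g'\in G$. Suppose that $\mu_{\mathbf v}Q(g)=\pi Q(g')$ for a word $\mathbf v$ and a permutation $\pi$. Then there are $k_1,\dots,k_n$, with $n\ge0$, such that $\mathbf v$ followed by the mutations at $\pi(C_{k_1}),\dots,\pi(C_{k_n})$ is a trivial word.*

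*Consequently, $Q(g)\sim Q(g')$ if and only if $Q(g)\cong Q(g'h)$ for some $h\in H$.*

*Proof.* Give $Q(g)$ its standard grading. Consider all graded quivers obtained by applying $\mathbf v$ and then mutating at a finite sequence of sets $\pi(C_{k_1}),\dots,\pi(C_{k_n})$. By Lemma 2(1), they all have nonnegative integer gradings. So we may choose one, say $Y$, of least total degree. By (7), its underlying quiver is
$$\pi\tau_{k_1}\cdots\tau_{k_n}Q(g'h),\qquad h=h_{k_1}\cdots h_{k_n}.$$

Apply Lemma 5 to this relabelled copy of $Q(g'h)$. Its registers have degree zero, so they satisfy $\delta_v=w_v\ge0$. On each of its cells $\pi(C_k)$, the function $\delta_v$ is constant. If this constant were negative, then by (F2), mutating at the whole cell would lower the total degree. That contradicts the choice of $Y$.

Thus $\delta_v(Y)\ge0$ for every $v$. By Lemma 2(2), the word leading to $Y$ is trivial. In particular the underlying quiver of $Y$ is $Q(g)$, so $Q(g)\cong Q(g'h)$. The converse implication follows from (7). ∎

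**Lemma 7.** *If $Q(g)\cong Q(1)$, then for each $c$ and $k$ there is an $l$ with $g_c\beta_k^c=\pm\beta_l^c$. In particular, there are only finitely many such $g\in G$.*

*Proof.* By Lemma 5 and the existence of the standard grading, the registers are exactly the vertices at which every grading vanishes. The greatest common divisors $\kappa_f$ of their rows are distinct. So an isomorphism $Q(g)\to Q(1)$ fixes each register and permutes the core.

Suppose it sends $((k,z),\sigma)$ to $((l,z'),\sigma')$. Comparing register entries gives $z_c\,g_c\beta_k^c=z_c'\,\beta_l^c$. Finiteness follows from (D3). ∎

## 5. Proof of Theorem A

### Facts from group theory

We use the normal form theorems for free and amalgamated products [LS, Ch. IV], together with the following classical results.

* **Borisov [Bo].** There is a finitely presented group with 12 defining relations whose word problem is undecidable.
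* **Higman–Neumann–Neumann [HNN].** A finitely generated group with $m$ defining relations embeds in a group with two generators and $m$ defining relations.
* **Mihailova [Mi].** Let $\Pi=\langle x_1,x_2\mid R_1,\dots,R_m\rangle$, and let $F_2$ be the free group on $x_1,x_2$. Let $L\le F_2\times F_2$ be generated by the $m+2$ elements $(x_1,x_1)$, $(x_2,x_2)$, $(1,R_1),\dots,(1,R_m)$. Then $(1,u)\in L$ if and only if $u=1$ in $\Pi$.
* **Tits** (see [Hu, §§5.3–5.4]). The geometric representation of a Coxeter group is faithful.

By the first three results, there is a subgroup $L=\langle\ell_1,\dots,\ell_{14}\rangle$ of $F_2\times F_2$ whose membership problem is undecidable.

### The data

Take $d=7$, with standard basis $e_1,\dots,e_7$. Put $\langle e_i,e_i\rangle=1$. For $i<j$, put
$$\langle e_i,e_j\rangle=\begin{cases}0&\text{if } i\le3<j\le6,\\-1&\text{otherwise.}\end{cases}$$
Let $s_i=\rho_{e_i}$ and $t=s_7$, and let $W=\langle s_1,\dots,s_7\rangle\le\mathrm{GL}_7(\mathbb Z)$. By Tits' theorem,
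$$W=A*\langle t\rangle,\qquad A=\langle s_1,s_2,s_3\rangle\times\langle s_4,s_5,s_6\rangle,$$
where each direct factor of $A$ is a free product of three groups of order two. Every element of $W$ preserves the form and is congruent to the identity modulo 2.

The subgroup $\langle s_1s_2,s_2s_3\rangle\times\langle s_4s_5,s_5s_6\rangle$ of $A$ is isomorphic to $F_2\times F_2$. We use it to regard $L$ as a subgroup of $A$.

Take $r=21$, and set
$$\beta_k^1=\beta_k^2=\beta_k^3=e_k\qquad(1\le k\le7),$$
$$\beta_{7+j}^1=\beta_{7+j}^3=e_7,\quad\beta_{7+j}^2=\ell_je_7\qquad(1\le j\le14).$$
Conditions (D1)–(D3) hold. The group $H\le W^3$ is generated by
$$h_k=(s_k,s_k,s_k)\quad(k\le7),\qquad h_{7+j}=(t,\ \ell_jt\ell_j^{-1},\ t).$$
Let $Q_0=Q(1)$. It has $8\cdot21+3\cdot7=189$ vertices.

**Lemma 8.** *If $g\in W^3$ and $Q(g)\sim Q_0$, then $g\in H$.*

*Proof.* By Proposition 6, $Q(gh)\cong Q(1)$ for some $h\in H$. Put $g'=gh\in W^3$. It suffices to show that $g'=1$.

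Let $i\le6$. By Lemma 7, $g'_ce_i=\pm\beta_l^c$ for some $l$. Since $g'_ce_i\equiv e_i\pmod2$, we must have $l=i$. As $g'_c$ is an isometry with $g_c'e_i=\pm e_i$, it commutes with $s_i$. Hence $g'_c$ centralises $A$.

In a free product, the centraliser of a nontrivial element of a factor lies in that factor. So $g_c'$ lies in the centre of $A$, which is trivial. ∎

For $\alpha\in A$, put
$$g_\alpha=(1,\ \alpha t\alpha^{-1}t,\ 1)\in W^3 .$$

**Lemma 9.** *If $\alpha\in L$, then $g_\alpha\in H$. If $\alpha\notin L$, then $g_\alpha^2\notin H$.*

*Proof.* The group $H$ contains the diagonal copy of $W$. So $U=\{x\in W:(1,x,1)\in H\}$ is a normal subgroup of $W$. Since
$$h_{7+j}h_7=(1,\ \ell_jt\ell_j^{-1}t,\ 1),$$
the image of $t$ in $W/U$ commutes with the image of each $\ell_j$, and hence with the image of $L$. This proves the first assertion.

For the second, consider the natural homomorphism to an amalgamated product,
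$$\psi:\ W=A*\langle t\rangle\longrightarrow P=A*_L\bigl(L\times\langle t\rangle\bigr).$$
The equality $\psi(g_1)=\psi(g_2)$ holds for the generators of $H$, and so for all $g\in H$.

Suppose $\alpha\notin L$. The eight factors of $(\alpha\cdot t\cdot\alpha^{-1}\cdot t)^2$ lie alternately in $A\setminus L$ and in $(L\times\langle t\rangle)\setminus L$. By the normal form theorem, their product is nontrivial in $P$. Thus $g_\alpha^2\notin H$. ∎

### The reduction

Given a word representing $\alpha\in F_2\times F_2$, we can compute the quiver $Q(g_\alpha^2)$ by multiplying integer matrices and applying (6). We claim that
$$\alpha\in L\iff Q(g_\alpha^2)\approx Q_0\iff Q(g_\alpha^2)\sim Q_0. \tag{9}$$

Suppose $\alpha\in L$. By Lemma 9 we can write $g_\alpha=h_{k_1}\cdots h_{k_n}$. Apply the sequence $M_{k_1},\dots,M_{k_n}$ twice to $Q_0$. Each $\tau_k$ then occurs an even number of times in (7), so the result is exactly $Q(g_\alpha^2)$. Thus the first statement implies the second.

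The second statement clearly implies the third. The third gives $g_\alpha^2\in H$ by Lemma 8, and then $\alpha\in L$ by Lemma 9.

Membership in $L$ is undecidable, so (9) proves Theorem A. ∎

### Proof of the Corollary

1. Add $n-189$ isolated vertices to both quivers in (9). They remain isolated under every mutation, and they do not affect either equivalence.

2. Either bound would confine the search for a mutation sequence to a computable finite set of 189-vertex quivers. This would decide equivalence with $Q_0$.

3. Mutation equivalence is recursively enumerable, since one can list all mutation sequences. So it many-one reduces to the halting problem.

   Conversely, the Novikov–Boone construction gives a finitely presented group to whose word problem the halting problem many-one reduces [Ro, Ch. 12]. Use this group in place of Borisov's. If it has $m$ relations, the argument above applies unchanged with $r=m+9$, and (9) is a many-one reduction. ∎

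## 6. Proof of Theorem B

Take $d=2$, with $\langle e_1,e_1\rangle=\langle e_2,e_2\rangle=1$ and $\langle e_1,e_2\rangle=-1$. Take $r=3$, with
$$\beta_1^c=\beta_2^c=e_1,\qquad\beta_3^c=e_2\qquad(c=1,2,3).$$
Conditions (D1)–(D3) hold, and $h_1=h_2$. The group $H$ is infinite, because
$$\rho_{e_1}\rho_{e_2}=\begin{pmatrix}3&-2\\2&-1\end{pmatrix}$$
has infinite order. The quiver $Q=Q(1)$ has 30 vertices.

Let $(\mathbf x,Q)$ be the initial seed of the coefficient-free cluster algebra, and let $\Gamma$ be its group of direct cluster automorphisms. We recall the following from [ASS, §2]. The elements of $\Gamma$ are the maps $x_v\mapsto x'_{\pi(v)}$, where $(\mathbf x',\pi Q)$ is a seed obtained from $(\mathbf x,Q)$ by mutations. Such a map carries mutation at $v$ to mutation at $\pi(v)$. Since $Q$ is connected, $\Gamma$ has index at most two in the full cluster automorphism group. So it suffices to treat $\Gamma$.

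Let $F=\langle\theta_1,\theta_2,\theta_3\mid\theta_k^2=1\rangle$. Define homomorphisms $h:F\to H$ and $\tau:F\to\langle\tau_1,\tau_2,\tau_3\rangle\cong(\mathbb Z/2)^3$ by $\theta_k\mapsto h_k$ and $\theta_k\mapsto\tau_k$. Put
$$K=\ker h\cap\ker\tau .$$

**Step 1: $K$ is free of infinite rank.** The subgroup $\ker\tau$ has finite index in $F$ and contains no conjugate of any $\theta_k$. By the Kurosh subgroup theorem it is free of finite rank. Its normal subgroup $K$ contains $(\theta_1\theta_2)^2\neq1$, and has infinite index because $H$ is infinite. By Schreier's theorem, a nontrivial normal subgroup of infinite index in a free group is not finitely generated [LS, Ch. I].

**Step 2: $K$ embeds in $\Gamma$.** For $u=\theta_{k_1}\cdots\theta_{k_n}\in F$, let $\mathbf x_u$ be the cluster obtained by applying $M_{k_1},\dots,M_{k_n}$ to the initial seed. It is well defined because $M_k$ is an involution on these seeds. By (7), the quiver of this seed is $\tau(u)Q(h(u))$.

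So each $u\in K$ defines an element $\phi_u\in\Gamma$ sending $\mathbf x$ to $\mathbf x_u$, with $\pi$ the identity. Since $\phi_u$ commutes with mutations,
$$\phi_u(\mathbf x_{u'})=\mathbf x_{uu'}\qquad(u\in K,\ u'\in F). \tag{10}$$
In particular, $u\mapsto\phi_u$ is a homomorphism.

To see that it is injective, start from the standard grading. Suppose that at some stage the grading is nonnegative and $\delta>0$ on $C_k$. Then $M_k$ increases the degrees on $C_k$. Apply Lemma 1 to the last mutation in $M_k$, whose vertex is adjacent to every vertex of the other cells. It shows that afterwards $\delta>0$ on those cells.

Hence the total degree strictly increases along any word with $k_q\ne k_{q+1}$ for all $q$. So $\mathbf x_u\ne\mathbf x$ whenever $u\ne1$.

**Step 3: the image has finite index.** By Lemma 7, the elements $u\in F$ with $Q(h(u))\cong Q$ form finitely many cosets $Ku_1,\dots,Ku_s$.

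Let $\phi\in\Gamma$ be given by a word $\mathbf v$ and a permutation $\pi$ with $\mu_{\mathbf v}Q=\pi Q$. Proposition 6 gives $u=\theta_{k_1}\cdots\theta_{k_n}$ such that $\mathbf v$, followed by the mutations at $\pi(C_{k_1}),\dots,\pi(C_{k_n})$, returns the initial seed. This means that $\phi$ maps $\mathbf x_u$ onto $\mathbf x$ as a set, and that $Q(h(u))\cong Q$.

Write $u=u'u_j$ with $u'\in K$. By (10), $\phi\phi_{u'}$ maps $\mathbf x_{u_j}$ onto $\mathbf x$. An automorphism is determined by its values on one cluster, so there are only finitely many possibilities for $\phi\phi_{u'}$. Thus the image of $K$ has finite index in $\Gamma$.

Finally, finite-index subgroups of finitely generated groups are finitely generated. So neither $\Gamma$ nor the full cluster automorphism group is finitely generated. ∎

**Remark.** The numbers 189 and 30 have not been optimised. By [ABBS] and Theorem A, the least $n$ for which mutation equivalence of $n$-vertex quivers is undecidable lies between 4 and 189. The argument does not address the decidability of mutation-acyclicity.
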